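# Bipermutive cellular automata randomize

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pivato and Yassawi proved that linear cellular automata drive a large class of measures to the uniform measure. We show that no algebraic structure is needed. Every bipermutive cellular automaton, on any finite alphabet and in any dimension, randomizes every stationary measure of finite energy. The convergence has a polynomial rate, and almost every individual orbit equidistributes. On two symbols, every nontrivial measure of completely positive entropy is randomized. We also prove randomization for a class of nonlinear reversible automata.

## 1. Introduction

Let $A$ be an alphabet with $q\ge2$ symbols, let $(\sigma^vx)_w=x_{v+w}$ be the shift on $A^{\mathbb Z^d}$, and let $\lambda$ be the uniform Bernoulli measure. A cellular automaton (CA) with finite neighbourhood $U\subset\mathbb Z^d$ and local rule $f:A^U\to A$ is the map
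$$F(x)_v=f\big((x_{v+w})_{w\in U}\big).$$
It *randomizes* a probability measure $\mu$ if $F^n\mu\to\lambda$ weak\* along a set of times of density one. We call $\mu$ *stationary* if it is shift-invariant.

The CA is *permutive at* $u\in U$ if $f$ is a bijective function of $x_u$ whenever the other variables are fixed. It is *bipermutive* if it is permutive at two distinct vertices of the convex hull of $U$. For $d=1$ this is the usual notion. Examples are all linear CA over $\mathbb Z/p$ ($p$ prime) with at least two nonzero coefficients, the rule $x_ix_{i+1}$ over any finite group or quasigroup, and the rules $x_i+\phi(x_{i+1},\dots,x_{i+r-1})+x_{i+r}$ over $\mathbb Z/q$ with $\phi$ arbitrary.

### Previous results

Miyamoto [Mi] and Lind [Li] discovered randomization for addition modulo 2. Following [FMMN], Pivato and Yassawi [PY1] proved it for all nontrivial linear CA over $\mathbb Z/p$ and all harmonically mixing measures. They treated further alphabets and measures in [PY2, PY3]. Hellouin de Menibus, Salo and Theyssier [HST] settled the case of endomorphisms of an abelian group shift $A^{\mathbb Z}$: such a CA randomizes all harmonically mixing measures if and only if it has no soliton. There are also results for rules assembled from affine ones [HMM], including certain multiplicative rules on nilpotent groups [P1].

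All of these results rely on algebraic structure. The problem for general permutive rules is raised in [P1], and simulations suggest that randomization does occur without such structure [HST, Ta]. Taati [Ta], who discusses the phenomenon as an instance of the second law of thermodynamics, records it as unknown even for
$$F(x)_i=x_{i-1}+x_{i+1}+\mathbf 1[x_i=2]\pmod 3$$
started from a biased Bernoulli measure.

For *invariant* measures of general bipermutive rules there is a structural result in dimension one. Extending a theorem of Pivato [P2], Tal [Tal] proved that under a stationary invariant measure, the law of a symbol given a half-line is uniform on a subset of $A$.

### New results

An *order* on $\mathbb Z^d$ will mean a relation $v\prec w\iff\ell(v)<\ell(w)$, where $\ell$ is a real linear functional that is injective on $\mathbb Z^d$. Every vertex of the convex hull of $U$ is the maximum of $U$ for some order.

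In Theorems A–C, $F$ is bipermutive with permutive vertices $u\neq u'$. We fix orders $\prec,\prec'$ for which $u,u'$ are the respective maxima of $U$. For stationary $\mu$, let $g_\mu(x)$ be the conditional law of $x_0$ given $(x_v)_{v\prec0}$. Our main hypothesis is that, for some $\varepsilon>0$,
$$g_\mu(x)(a)\ge\varepsilon\quad\text{for all }a\in A\text{ and }\mu\text{-a.e. }x.\tag{1}$$
This holds whenever $\mu$ has *finite energy*, meaning that $\mu(x_0=a\mid x_v,\ v\ne0)\ge\varepsilon$ almost surely for all $a$. Fully supported Bernoulli measures, Markov measures with positive transition probabilities, and Gibbs measures of absolutely summable interactions all have finite energy.

For stationary $\nu$ define
$$D_k(\nu)=\log q-k^{-d}H_\nu\big(x_{[0,k)^d}\big).$$
This is the relative entropy per site of $\nu$ with respect to $\lambda$ on a cube of side $k$.

**Theorem A.** *There are $C,\alpha>0$, depending only on $q,U,\varepsilon$, such that for every stationary $\mu$ satisfying (1), all $k,N\ge1$ and all $m\ge0$,*
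$$\frac1N\sum_{n=m}^{m+N-1}D_k(F^n\mu)\le C\Big(\frac kN\Big)^{\alpha}.$$
*In particular, $F$ randomizes $\mu$.*

**Theorem B.** *Under the same hypotheses there is $\gamma=\gamma(q,U,\varepsilon)>0$ with the following properties.*

1. *For all but $O(N^{1-\gamma})$ of the times $1\le n<N$, the marginal of $F^n\mu$ on a cube of side $\lfloor n^\gamma\rfloor$ is within $n^{-\gamma}$ of uniform in total variation.*
2. *For every function $\varphi$ of finitely many coordinates and every bounded sequence $(c_n)$, for $\mu$-a.e. $x$,*
$$\sum_{n<N}c_n\Big(\varphi(F^nx)-\int\varphi\,d\lambda\Big)=O(N^{1-\gamma}).$$

Thus $\mu$-almost every orbit is equidistributed for $\lambda$, even along prime times.

The next theorem removes the lower bound (1). It is a nonlinear counterpart of the Johnson–Rudolph theorem [JR] on the circle. A stationary measure has *completely positive entropy* (CPE) if every nontrivial factor of the shift action has positive entropy. For $d=1$ this is the Kolmogorov property. We write $h(\mu)$ for the entropy per site.

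**Theorem C.** *$F$ randomizes the stationary measure $\mu$ in each of the following cases.*

1. *$g_\mu$ has full support almost surely.*
2. *$\mu$ is CPE and $g_\mu$ has full support with positive probability. The latter condition holds if $h(\mu)>\log(q-1)$.*
3. *$\mu$ is CPE with $h(\mu)>0$, $A=\mathbb Z/q$ with $q$ prime, and $f=cx_u+f_0$, where $f_0$ does not depend on $x_u$.*

In particular, every nontrivial CPE measure is randomized by every binary bipermutive CA, and by every nontrivial linear CA over $\mathbb Z/p$, in any dimension.

Our last theorem goes beyond bipermutive rules.

**Theorem D.** *The following one-dimensional CA randomize every stationary measure of finite energy.*

1. *Every positively expansive CA that is permutive at one endpoint of its neighbourhood.*
2. *Every second-order CA $T(x,y)=(y,F(y)-x)$ on $(A\times A)^{\mathbb Z}$, where $A$ is a finite abelian group and $F$ is any CA with neighbourhood $[l,r]$, $l\le r$, that is permutive at $l$ and at $r$, provided $l+r\ne0$.*

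The automata in part 2 are reversible, and $F$ need not be linear. The linear case $A=\mathbb Z/2$, $F=\sigma$ is the example of Maass and Martínez [MM].

### Method

Consider the conditional probability, given the past, of the symbol that actually occurs at a site. One permutive vertex makes this quantity almost conserved along a ray in space-time. The other makes distant times almost independent. A quantity with both properties is almost constant, so the conditional law is almost uniform on its support. Condition (1) is preserved by the dynamics and forces that support to be all of $A$.

The conservation of conditional probabilities is an idea from Rudolph's theorem [Ru], applied to invariant measures of CA in [HMM, P2, Tal]. Once the preservation of (1) is noticed, the qualitative one-dimensional case of Theorem A can also be deduced from Tal's theorem. We instead prove a finite inequality that needs no invariance and holds in every dimension. Its errors are increments of $D_k$ between comparable scales, so iterating it gives a power law.

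## 2. Preliminaries

Logarithms are natural. We write $H$ for entropy, $I$ for mutual information, $\mathrm{KL}$ for relative entropy, $\|p-p'\|=\frac12\sum_a|p(a)-p'(a)|$, and $\upsilon$ for the uniform law on $A$. A permutation $\pi$ of $A$ acts on laws by $(\pi p)(\pi a)=p(a)$. We use the standard inequalities
$$2\|p-p'\|^2\le \mathrm{KL}(p\,\|\,p'),\qquad \sum_a\Big(\sqrt{p(a)}-\sqrt{p'(a)}\Big)^2\le \mathrm{KL}(p\,\|\,p'),\tag{2}$$
$$\mathrm{KL}(p\,\|\,\upsilon)\le q\sum_a\big(p(a)-1/q\big)^2.\tag{3}$$

Put $G=\sigma^{-u}F$, $U_0=U-u$ and $w=u'-u$. Then $G$ has neighbourhood $U_0$, whose $\prec$-maximum is $0$ and whose $\prec'$-maximum is $w$. For stationary $\nu$ we have $G^n\nu=F^n\nu$. Let $nU_0$ denote the $n$-fold sumset.

**Lemma 1.** *$G^n$ has neighbourhood $nU_0$ and is permutive at $0$ and at $nw$. These points are the maxima of $nU_0$ for $\prec$ and $\prec'$ respectively.*

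*Proof.* Only permutivity needs an argument. Let $e\in\{0,w\}$. The symbol $(G^{n+1}x)_0$ is a function of the symbols $(G^nx)_y$, $y\in U_0$. By maximality of $e$, the variable $x_{(n+1)e}$ enters only through $(G^nx)_e$. The claim follows by induction. ∎

Let $P_R=\{v\prec0:|v|_\infty\le R\}$ and $\delta_R(\nu)=\log q-H_\nu(x_0\mid x_{P_R})$. Define $P'_R$ and $\delta'_R$ in the same way using $\prec'$.

**Lemma 2.** *For stationary $\nu$ and integers $K>2R$, both $\delta_R(\nu)$ and $\delta'_R(\nu)$ are at most $(1-2R/K)^{-d}D_K(\nu)$.*

*Proof.* By the chain rule, $K^dD_K(\nu)$ is the sum over $v\in[0,K)^d$ of the nonnegative terms
$$\log q-H_\nu\big(x_v\mid x_{v'}:\ v'\in[0,K)^d,\ v'\prec v\big).$$
For at least $(K-2R)^d$ sites the conditioning includes $v+P_R$, and then the term is at least $\delta_R(\nu)$. The same argument applies to $\prec'$. ∎

Letting $K\to\infty$ and then $R\to\infty$ gives
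$$h(\mu)\le\int H(g_\mu)\,d\mu.\tag{4}$$

## 3. The main inequality

Since $0\prec'w$, we can fix a positive integer $s$ such that, for every $k$, every point of $[0,k)^d$ is $\prec'$-smaller than every point of $[0,k)^d+skw$. We take $s$ divisible by $q-1$. Put $\rho=\max_{y\in U_0}|y|_\infty$ and $R_0=1+2s\rho$.

Fix a stationary measure $\nu$ and a scale $k$. Set
$$B=[0,k)^d,\qquad B_v=\{v'\in B:v'\prec v\},\qquad j=sk,\qquad R=R_0k.$$
Let $Y$ have law $\nu$, and let $Z=G^jY$. For $v\in B$ define three random laws on $A$:

- $p_v$ is the law of $Y_v$ given $Y_{B_v}$;
- $p'_v$ is the law of $Z_v$ given $Z_{B_v}$;
- $r_v$ is the law of $Y_v$ given $Y_{v+P_R}$.

By Lemma 1, $Z_v=\pi_v(Y_v)$ for a permutation $\pi_v$ determined by $Y_{v+P_R}$. Both $Y_{B_v}$ and $Z_{B_v}$ are also determined by $Y_{v+P_R}$, because $B_v\subset B_v+jU_0\subset v+P_R$.

We write $\mathbf E$ and $\mathbf P$ for expectation and probability that include an independent uniform choice of $v\in B$. The chain rule gives
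$$D_k(\nu)=\mathbf E\,\mathrm{KL}(p_v\,\|\,\upsilon).\tag{5}$$
Define the nonnegative quantity
$$\Theta_k(\nu)=\mathbf E\,\mathrm{KL}(r_v\,\|\,p_v)+\mathbf E\,\mathrm{KL}(\pi_vr_v\,\|\,p'_v)+\frac{I(Y_B;Z_B)}{|B|}.$$

**Lemma 3.** *For an integer $M>2R_0$, put $\kappa_M=(1-2R_0/M)^{-d}$. Then*
$$\Theta_k(\nu)\le3\kappa_MD_{Mk}(\nu)-D_k(\nu)-2D_k(G^{sk}\nu).$$

*Proof.* We treat the three terms of $\Theta_k$ in turn. For fixed $v$,
$$\mathbb E\,\mathrm{KL}(r_v\|p_v)=H(Y_v\mid Y_{B_v})-H(Y_v\mid Y_{v+P_R}).$$
Averaging over $v$ shows that the first term equals $\delta_R(\nu)-D_k(\nu)$.

The law of $Z_v$ given $Y_{v+P_R}$ is $\pi_vr_v$, and $Z_{B_v}$ is a function of $Y_{v+P_R}$. Hence
$$\mathbb E\,\mathrm{KL}(\pi_vr_v\|p'_v)=H(Z_v\mid Z_{B_v})-H(Y_v\mid Y_{v+P_R}).$$
So the second term equals $\delta_R(\nu)-D_k(G^j\nu)$.

For the third term we use the other vertex. Fix $v\in B$ and let $Q=v+jw+P'_R$. Every point of $B+jU_0$ lies within distance $k+2j\rho=R$ of $v+jw$. By the choice of $s$, we have $B\subset Q$. By Lemma 1, $Y_Q$ determines $Z_{v'}$ for all $v'\in B$ with $v'\prec'v$. Also, given $Y_Q$, the symbol $Z_v$ is a bijective function of $Y_{v+jw}$. Therefore
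$$H\big(Z_v\mid Y_B,\ (Z_{v'})_{v'\in B,\,v'\prec'v}\big)\ge H(Y_{v+jw}\mid Y_Q)=\log q-\delta'_R(\nu).$$
Summing over $v$ gives $H(Z_B\mid Y_B)\ge|B|(\log q-\delta'_R(\nu))$. So the third term is at most $\delta'_R(\nu)-D_k(G^j\nu)$.

Add the three estimates and apply Lemma 2 with $K=Mk$. ∎

Next we bound $\Theta_k$ from below. Call a function $\Phi(p,a)\in[0,1]$ of a law $p$ and a symbol $a$ *admissible* if
$$|\Phi(p,a)-\Phi(p',a)|\le\|p-p'\|\qquad\text{and}\qquad\Phi(\pi p,\pi a)=\Phi(p,a)$$
for every permutation $\pi$ that can occur as some $\pi_v$. The function $\Phi(p,a)=p(a)$ is always admissible. Let $V_\Phi(p)$ be the variance of $\Phi(p,a)$ when $a$ has law $p$.

**Lemma 4.** *If $\Phi$ is admissible, then $\mathbf E\,V_\Phi(p_v)\le2\Theta_k(\nu)$.*

*Proof.* Fix $v$, and put
$$\Psi(a)=\big(\Phi(p_v,a)-\Phi(p'_v,Z_v)\big)^2\in[0,1].$$
Since $\Phi(r_v,Y_v)=\Phi(\pi_vr_v,Z_v)$, the Lipschitz bound and (2) give
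$$\Psi(Y_v)\le\big(\|p_v-r_v\|+\|\pi_vr_v-p'_v\|\big)^2\le\mathrm{KL}(r_v\|p_v)+\mathrm{KL}(\pi_vr_v\|p'_v).\tag{6}$$

Let $\tilde p_v$ be the law of $Y_v$ given $(Y_{B_v},Z_B)$. The function $\Psi$ is determined by $(Y_{B_v},Z_B)$, so $\mathbb E\sum_a\tilde p_v(a)\Psi(a)=\mathbb E\,\Psi(Y_v)$.

A variance is at most the mean square deviation from any constant. Using $p_v\le2\tilde p_v+2(\sqrt{p_v}-\sqrt{\tilde p_v})^2$ and (2), we obtain
$$V_\Phi(p_v)\le\sum_ap_v(a)\Psi(a)\le2\sum_a\tilde p_v(a)\Psi(a)+2\,\mathrm{KL}(\tilde p_v\|p_v).$$
Taking expectations,
$$\mathbb E\,V_\Phi(p_v)\le2\,\mathbb E\,\Psi(Y_v)+2I(Y_v;Z_B\mid Y_{B_v}).$$
Now average over $v$, using (6) and the chain rule $\sum_vI(Y_v;Z_B\mid Y_{B_v})=I(Y_B;Z_B)$. ∎

We will apply these lemmas with $Y=G^nx$, where $x$ has a stationary law $\mu$. By Lemma 1, $Y_v=\pi_{n,v}(x_v)$, where both the permutation $\pi_{n,v}$ and the pattern $Y_{B_v}$ are determined by $(x_{v'})_{v'\prec v}$. Consequently
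$$p_v=\mathbb E\big[\pi_{n,v}\,g_\mu(\sigma^vx)\ \big|\ Y_{B_v}\big].\tag{7}$$

Given an interval $J$ of $N$ nonnegative integers, write $a_k=\frac1N\sum_{n\in J}D_k(G^n\mu)$. Since $0\le D_k\le\log q$, translating $J$ by $sk$ changes this average by at most $sk\log q/N$. Lemma 3 therefore gives
$$\frac1N\sum_{n\in J}\Theta_k(G^n\mu)\le3\kappa_Ma_{Mk}-3a_k+\frac{2sk\log q}{N}.\tag{8}$$

## 4. Proof of Theorem A

By (1) and (7), $p_v(a)\ge\varepsilon$ for all $a$, at every time and every scale. Take $\Phi(p,a)=p(a)$. If $p\ge\varepsilon$, then (3) gives
$$V_\Phi(p)=\min_b\sum_ap(a)\big(p(a)-b\big)^2\ge\varepsilon\sum_a\big(p(a)-1/q\big)^2\ge\frac\varepsilon q\,\mathrm{KL}(p\|\upsilon).$$
With $c=\varepsilon/(2q)$, Lemma 4 and (5) yield
$$c\,D_k(G^n\mu)\le\Theta_k(G^n\mu).$$

Choose $M>2R_0$ with $3\kappa_M\le3+c/2$, and set $\theta=(3+c/2)/(3+c)\in(\frac12,1)$. Apply (8) with $J=[m,m+N)$. For every $k$ we get
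$$a_k\le\theta\,a_{Mk}+\frac{sk\log q}{N}.$$
Iterate this $t$ times. Since $\theta M\ge2$,
$$a_k\le\theta^t\log q+\frac{sk\log q}N\sum_{i<t}(\theta M)^i\le\theta^t\Big(1+\frac{skM^t}{N}\Big)\log q.$$
For $k\le N$, take $t=\lfloor\log_M(N/k)\rfloor$. Then
$$a_k\le2(1+s)\log q\cdot(k/N)^\alpha,\qquad\alpha=\frac{\log(1/\theta)}{\log M}.$$
For $k>N$ this bound is trivial. The choice of $s$ involves only $q$, $U$ and the two vertices, so the constants can be chosen to depend only on $q,U,\varepsilon$.

Finally, for each $k$ the nonnegative sequence $D_k(F^n\mu)$ tends to zero in Cesàro mean, hence in density. By (2) and a diagonal argument, $F$ randomizes $\mu$. ∎

## 5. Proof of Theorem B

Let $\tau_k(\nu)$ be the total variation distance between $\nu$ and $\lambda$ on a cube of side $k$. It is nondecreasing in $k$, and $\tau_k^2\le k^dD_k$ by (2). Put $\beta=\alpha/(2d+2\alpha)$ and $\gamma=\beta/6$. Theorem A and the Cauchy–Schwarz inequality give
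$$\frac1N\sum_{n<N}\tau_{\lfloor N^\beta\rfloor}(F^n\mu)=O(N^{-\alpha/4}).\tag{9}$$
If $n<N$ is exceptional in part 1, its summand in (9) exceeds $N^{-\gamma}$. Since $2\gamma\le\alpha/4$, part 1 follows from Markov's inequality.

For part 2, assume $\int\varphi\,d\lambda=0$, and let $\varphi$ depend on the finite set $W$. First consider $x$ with law $\lambda$. Revealing the symbols of $Fx$ on any finite set in $\prec$-increasing order shows that $F\lambda=\lambda$.

We claim that $x_W$ and $(F^nx)_W$ are independent for all large $n$. One of the two vertices is nonzero. They play the same role in this claim, so suppose $u\ne0$.

- If $u\prec0$, then $W+nU$ is disjoint from $W$ for large $n$.
- If $u\succ0$, then all of $W$ precedes all of $W+nu$ for large $n$. Reveal the symbols $(F^nx)_v$, $v\in W$, in increasing order. By Lemma 1, each is uniform given $x_W$ and the previous ones.

This proves the claim. It follows that the functions
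$$\psi_n=\frac1L\sum_{t<L}c_{n+t}\,\varphi\circ F^t$$
satisfy $\|\psi_n\|_{L^2(\lambda)}=O(L^{-1/2})$, uniformly in $n$. They are uniformly bounded, and each depends on a cube of side at most $C_\varphi L$.

Take $L=\lfloor N^\beta/C_\varphi\rfloor$ and put $S_N=\sum_{n<N}c_n\,\varphi\circ F^n$. Then $S_N=\sum_{n<N}\psi_n\circ F^n+O(L)$, so (9) gives
$$\frac1N\int|S_N|\,d\mu=O\big(L/N+L^{-1/2}+N^{-\alpha/4}\big)=O(N^{-3\gamma}).$$
Let $N_i=\lceil i^{1/\gamma}\rceil$. Then $\mu(|S_{N_i}|>N_i^{1-\gamma})=O(i^{-2})$. By the Borel–Cantelli lemma, almost surely $|S_{N_i}|\le N_i^{1-\gamma}$ for all large $i$. Since $N_{i+1}-N_i=O(N_i^{1-\gamma})$, part 2 follows. ∎

## 6. Proof of Theorem C

We use the following special case of a theorem of Rudolph and Weiss [RW].

> If $\mu$ is CPE, $\zeta$ is a measurable function with finitely many values, and $\eta>0$, then there is $L$ such that
> $$H\big((\zeta\circ\sigma^v)_{v\in S}\big)\ge|S|\,\big(H(\zeta)-\eta\big)$$
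> for every finite set $S$ contained in a coset of $L\mathbb Z^d$.

The entropy criterion in case 2 follows from (4). It suffices to prove that the averages $a_k$ over $J=[0,N)$ tend to zero for each $k$. Suppose they do not.

**Step 1: choice of scales and times.** Pass to a subsequence of $N$ along which every $a_k$ has a limit $\bar a_k$, with $\bar a=\sup_k\bar a_k>0$. Subadditivity of entropy gives $D_K\ge(k\lfloor K/k\rfloor/K)^dD_k$, so $\bar a_k\to\bar a$ as $k\to\infty$. By (8), along our subsequence,
$$\limsup_{k\to\infty}\ \limsup_{N\to\infty}\ \frac1N\sum_{n<N}\Theta_k(G^n\mu)\le3(\kappa_M-1)\bar a.$$
Letting $M\to\infty$ shows that the left side is zero.

On the other hand, when $k$ and then $N$ are large, the proportion of $n<N$ with $D_k(G^n\mu)\ge\bar a/2$ is bounded below by a positive constant. Hence there are $k_i\to\infty$ and $n_i$ such that
$$\Theta_{k_i}(G^{n_i}\mu)\to0,\qquad D_{k_i}(G^{n_i}\mu)\ge\bar a/2.$$
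We use the notation of Section 3 with $k=k_i$ and $Y=G^{n_i}x$. All limits below are taken as $i\to\infty$.

**Step 2: the conditional laws approach a finite set.** In cases 1 and 2, let $\mathcal U$ be the set of uniform laws on nonempty subsets of $A$. It is the zero set of the continuous function $V_\Phi$ for $\Phi(p,a)=p(a)$.

In case 3, let $\mathcal U$ consist of $\upsilon$ and the point masses. Here $\pi_v(a)=c^ja+\text{const}$, which is a translation because $q-1$ divides $j$. Thus all the functions $\Phi_b(p,a)=p(a+b)$, $b\in A$, are admissible. If $\sum_bV_{\Phi_b}(p)=0$, then $p$ is invariant under translation by the difference of any two points of its support. Since $q$ is prime, this forces $p\in\mathcal U$.

In all cases, Lemma 4 and compactness show that $\operatorname{dist}(p_v,\mathcal U)\to0$ in $\mathbf P$-probability. Every element of $\mathcal U\setminus\{\upsilon\}$ is at distance at least $1/q$ from $\upsilon$. Define
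$$\chi_v=\mathbf 1\big[\|p_v-\upsilon\|>1/(2q)\big].$$
By (5), $\bar a/2\le\log q\cdot\mathbf E\chi_v+o(1)$. Hence
$$\liminf\mathbf E\chi_v>0.\tag{10}$$

**Step 3: the field $\chi$ has negligible entropy.** Define $\chi'_v$ in the same way from $p'_v$. Permutations fix $\upsilon$, so
$$\big|\,\|p_v-\upsilon\|-\|p'_v-\upsilon\|\,\big|\le\|p_v-r_v\|+\|\pi_vr_v-p'_v\|.$$
The right side tends to zero in probability, by (2) and the definition of $\Theta_k$. Together with Step 2, this gives $\mathbf P(\chi_v\ne\chi'_v)\to0$. Fano's inequality at each site and concavity then give $H(\chi_B\mid\chi'_B)=o(|B|)$. Since $\chi_B$ is a function of $Y_B$ and $\chi'_B$ is a function of $Z_B$,
$$H(\chi_B)\le H(\chi_B\mid\chi'_B)+I(Y_B;Z_B)=o(|B|).\tag{11}$$

**Step 4: comparison with the initial configuration.** Let $\omega(p)=\min_ap(a)$ in cases 1 and 2, and let $\omega(p)=1-\max_ap(a)$ in case 3. This function is continuous, nonnegative, concave and permutation-invariant, and it vanishes on $\mathcal U\setminus\{\upsilon\}$.

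Since $\chi_v$ is determined by $Y_{B_v}$, equation (7), Jensen's inequality and Step 2 give
$$\mathbf E\big[\chi_v\,\omega(g_\mu(\sigma^vx))\big]\le\mathbf E\big[\chi_v\,\omega(p_v)\big]\to0.$$
For any fixed $t>0$, the stationary field $\zeta_v=\mathbf 1[\omega(g_\mu(\sigma^vx))>t]$ therefore satisfies
$$\mathbf E\,\chi_v\zeta_v\to0.\tag{12}$$
In case 1, $\mu(\zeta_0=0)\to0$ as $t\to0$, so (12) contradicts (10).

**Step 5: the CPE cases.** In cases 2 and 3, fix $t$ with $\mathbb E\zeta_0>0$. In case 3 this is possible by (4). Given $\eta>0$, take $L$ from the Rudolph–Weiss theorem. If $S$ is the intersection of $B$ with a coset of $L\mathbb Z^d$, then
$$\sum_{v\in S}I(\zeta_v;\chi_v)\le|S|H(\zeta_0)-H(\zeta_S\mid\chi_B)\le\eta|S|+H(\chi_B).$$
Sum over the $L^d$ cosets and use (11). Since $\eta$ is arbitrary, $|B|^{-1}\sum_{v\in B}I(\zeta_v;\chi_v)\to0$. By the first inequality in (2),
$$\mathbf E\,\chi_v\zeta_v=\mathbf E\chi_v\cdot\mathbb E\zeta_0+o(1).$$
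This contradicts (10) and (12). ∎

## 7. Proof of Theorem D

We first prove a variant of the Pivato–Tal theorem. A one-sided determinism condition takes the place of the second permutive vertex.

**Proposition 5.** *Let $\xi$ be a stationary $A$-valued random field on $\mathbb Z^2$, and let $\ell(i,t)=i+rt$ with $r\in\mathbb Z$. Let $\mathcal P$ be the σ-algebra generated by $\{\xi_z:\ell(z)<0\}$, and let $p$ be the law of $\xi_{0,0}$ given $\mathcal P$. Suppose that, almost surely:*

- *(a) $\xi_{-r,1}=\pi(\xi_{0,0})$ for a $\mathcal P$-measurable permutation $\pi$;*
- *(b) $\xi_{0,0}$ is a function of the symbols on a fixed finite subset of $\{\ell>0\}$;*
- *(c) $p$ has full support.*

*Then $p=\upsilon$ almost surely.*

*Proof.* After the change of coordinates $(i,t)\mapsto(i+rt,t)$, we may assume $r=0$. Let $\mathcal I$ be the σ-algebra of events invariant under the vertical shift.

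The vertical shift preserves $\mathcal P$. It therefore carries $p$ to the law of $\xi_{0,1}$ given $\mathcal P$, which is $\pi p$. Since $(\pi p)(\xi_{0,1})=p(\xi_{0,0})$, the random variable $p(\xi_{0,0})$ is $\mathcal I$-measurable.

Fix $b\in\mathbb R$, let $\psi_0=\mathbf 1[p(\xi_{0,0})>b]$, and let $\psi_i$ be its horizontal translates. All of them are $\mathcal I$-measurable. We show that the process $(\psi_i)$ has entropy zero.

Choose $e$ so that the finite set in (b) lies in $[1,e]\times[-e,e]$. Iterating (b), we see that the symbols on $Q_L=[-L,L]^2$ are determined by those on
$$C_L=(L,L+e]\times[-L',L'],\qquad L'=L+(2L+1)e.$$
The block $\xi_{C_L}$ is a segment of length $O(L)$ of a vertically stationary process with alphabet $A^e$. By the ergodic decomposition of entropy, conditioning on $\mathcal I$ does not change the entropy rate of this process. The horizontal position of the strip is irrelevant, because horizontal shifts preserve $\mathcal I$. Hence $I(\xi_{C_L};\mathcal I)=o(L)$. It follows that
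$$
\begin{aligned}
H(\psi_{-L},\dots,\psi_L)&\le\sum_{|i|\le L}H(\psi_i\mid\xi_{Q_{2L}})+I(\xi_{Q_{2L}};\mathcal I)\\
&\le(2L+1)\,H(\psi_0\mid\xi_{Q_L})+I(\xi_{C_{2L}};\mathcal I)=o(L),
\end{aligned}
$$
where $H(\psi_0\mid\xi_{Q_L})\to0$ by martingale convergence.

Thus $\psi_0$ is almost surely a function of $(\psi_i)_{i<0}$, and these variables are $\mathcal P$-measurable. Since $b$ was arbitrary, $p(\xi_{0,0})$ is $\mathcal P$-measurable. So $p$ is constant on its support, and (c) finishes the proof. ∎

Both parts of Theorem D use the following construction. Let $(z^n)_{n\ge0}$ be the rows of a space-time diagram started from $\mu$. Choose $n$ uniformly in $[0,N)$ and consider the field $(z^{n+t}_i)_{i,t}$, filled with a fixed symbol where $n+t<0$. Let $\xi$ be any subsequential limit in law as $N\to\infty$. It is stationary on $\mathbb Z^2$ and obeys the local rule.

We will use $\xi$ to show that every limit point of the Cesàro averages of the iterates of $\mu$ is $\lambda$. This implies convergence in density, because $\lambda$ is an extreme point of the set of stationary measures (see [JR] or [HST]).

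**Proof of part 1.** Reflecting if necessary, assume that $F$ is permutive at the right endpoint $r$ of its neighbourhood. Positive expansivity forces $r>0$, since otherwise changes far to the right never reach a fixed window. Let $z^n=F^nx$ and $\ell(i,t)=i+rt$. We check the hypotheses of Proposition 5.

Condition (a) is permutivity. By positive expansivity, for some $W$ the symbols $(F^tx)_i$ with $1\le i\le W$ and $t\ge0$ determine $x$. By compactness, a fixed finite set of them determines $x_0$. This gives (b).

For (c), note that $z^n_0$ is a bijective function of $x_{rn}$ given $(x_i)_{i<rn}$. Those same coordinates determine every $z^{n+t}_i$ with $\ell(i,t)<0$. Finite energy therefore gives, in the limit,
$$\mathbb P(\xi_{0,0}=a,\ \xi_S=\mathbf b)\ge\varepsilon\,\mathbb P(\xi_S=\mathbf b)$$
for every finite $S\subset\{\ell<0\}$ and every pattern $\mathbf b$. Hence $p\ge\varepsilon$.

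By Proposition 5, each symbol of a row of $\xi$ is uniform given the symbols to its left. So each row has law $\lambda$. ∎

**Proof of part 2.** Since $l\le r$ and $l+r\neq0$, we may reflect and assume $r>0$. Put $z^{-1}=x$, $z^0=y$ and $z^{n+1}=F(z^n)-z^{n-1}$. The limit field satisfies
$$\xi_{i,t+1}+\xi_{i,t-1}=f(\xi_{i+l,t},\dots,\xi_{i+r,t}).\tag{13}$$

Let $\ell(i,t)=i+rt$, and consider the sites appearing in (13) when $i=t=0$. The maximum of $\ell$ on them is attained exactly at $(0,1)$ and $(r,0)$. Permutivity at $r$ then gives (a). Because $l\ne-r$, the minimum is attained at a single site, either $(0,-1)$ or $(l,0)$. Equation (13) can be solved for the symbol at that site, which gives (b).

By induction, $z^n_i$ is a function of $x$ and $(y_{i'})_{i'\le i+rn}$, and it is bijective in $y_{i+rn}$. Condition (c) now follows from finite energy as in part 1.

Thus each symbol of $\xi$ is uniform given all symbols with a smaller value of $\ell$. If $l<0$, the mirror image of this argument gives the same conclusion for $\ell'(i,t)=-i+|l|t$.

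Consider the vertical strip $\min(l,0)\le i<r$ over any finite time interval. Reveal its symbols row by row, in increasing time. Within a row use the order $0,1,\dots,r-1$, followed by $-1,-2,\dots,l$ if $l<0$. A site with $i\ge0$ has larger $\ell$ than every site revealed before it. A site with $i<0$ has larger $\ell'$ than every site revealed before it. Hence the symbols in the strip are independent and uniform.

Solving (13) for $\xi_{i+r,t}$ shows that the strip determines every column to its right. By stationarity, the law of $\xi$ is therefore uniquely determined. In particular it depends neither on $\mu$ nor on the subsequence. The uniform measure on $(A\times A)^{\mathbb Z}$ has finite energy and is $T$-invariant. Taking it as the initial measure shows that two consecutive rows of $\xi$ have the uniform law. ∎

## 8. Remarks on the hypotheses

1. Exceptional times cannot be avoided in general. For addition modulo 2 and a biased Bernoulli measure, convergence fails along the powers of 2 [Li].
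2. CPE cannot be replaced by ergodicity in Theorem C. Put independent fair bits at even sites and zeros at odd sites, and average this measure with its shift. The result is ergodic, has positive entropy, and is fixed by the square of the rule $x_i+x_{i+1}\bmod 2$.
3. The condition $l+r\neq0$ cannot be dropped from Theorem D. For $F(y)_i=y_{i-r}+y_{i+r}$, the map $T$ merely translates the sequence $(y_i-x_{i+r})_i$.
4. Our proofs use stationarity of $\mu$, which the Fourier methods for linear rules do not need. They also leave open general one-sided permutive rules, such as Rule 30.

## References

[FMMN] P. Ferrari, A. Maass, S. Martínez, P. Ney, Cesàro mean distribution of group automata starting from measures with summable decay, *Ergodic Theory Dynam. Systems* 20 (2000).

[HMM] B. Host, A. Maass, S. Martínez, Uniform Bernoulli measure in dynamics of permutative cellular automata with algebraic local rules, *Discrete Contin. Dyn. Syst.* 9 (2003).

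[HST] B. Hellouin de Menibus, V. Salo, G. Theyssier, Characterizing asymptotic randomization in abelian cellular automata, *Ergodic Theory Dynam. Systems* 40 (2020); arXiv:1703.07289.

[JR] A. Johnson, D. Rudolph, Convergence under $\times_q$ of $\times_p$ invariant measures on the circle, *Adv. Math.* 115 (1995).

[Li] D. Lind, Applications of ergodic theory and sofic systems to cellular automata, *Physica D* 10 (1984).

[Mi] M. Miyamoto, An equilibrium state for a one-dimensional life game, *J. Math. Kyoto Univ.* 19 (1979).

[MM] A. Maass, S. Martínez, Time averages for some classes of expansive one-dimensional cellular automata, in *Cellular Automata and Complex Systems*, Kluwer, 1999.

[P1] M. Pivato, Multiplicative cellular automata on nilpotent groups: structure, entropy, and asymptotics, *J. Stat. Phys.* 110 (2003); arXiv:math/0108084.

[P2] M. Pivato, Invariant measures for bipermutative cellular automata, *Discrete Contin. Dyn. Syst.* 12 (2005); arXiv:math/0306211.

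[PY1] M. Pivato, R. Yassawi, Limit measures for affine cellular automata, *Ergodic Theory Dynam. Systems* 22 (2002), 1269–1287.

[PY2] M. Pivato, R. Yassawi, Limit measures for affine cellular automata II, *Ergodic Theory Dynam. Systems* 24 (2004).

[PY3] M. Pivato, R. Yassawi, Asymptotic randomization of sofic shifts by linear cellular automata, *Ergodic Theory Dynam. Systems* 26 (2006); arXiv:math/0306136.

[Ru] D. Rudolph, $\times2$ and $\times3$ invariant measures and entropy, *Ergodic Theory Dynam. Systems* 10 (1990).

[RW] D. Rudolph, B. Weiss, Entropy and mixing for amenable group actions, *Ann. of Math.* 151 (2000).

[Ta] S. Taati, Statistical equilibrium in deterministic cellular automata, in *Probabilistic Cellular Automata*, Springer, 2018; arXiv:1505.06464.

[Tal] M. Tal, On a constraint on invariant measures of certain cellular automata (bi-permutative and more), arXiv:2604.10124 (2026).
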